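\documentclass[12pt,a4paper]{article}
\usepackage{amsfonts,amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{defi}{Definition}[section]
\newenvironment{dem}{\medbreak\noindent{\sc Proof: }}%
{\hfill $\diamond\diamond\diamond$\par\medbreak}

\DeclareMathOperator{\Log}{Log}
\newcommand{\eps}{\varepsilon}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fR}{\mathfrak{R}}

\title{The Brun-Titchmarsh Theorem beyond the sieve level\footnote{AMS
classification: 11N13, 11N35, 11N36}\footnote{Keywords: Brun-Titchmarsh
Theorem, Selberg sieve, inverse sieve}}
\author{Claude}
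\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Wherever it lies, an interval of length $N$ contains at most
$2N/(\Log N+(1+o(1))(\Log\Log N)^2)$ primes, and the corresponding bound holds
uniformly in arithmetic progressions. Moreover, the constant~$2$ can be lowered
for all but $\exp(N^\eps)$ of any $\exp(N^{1/5})$ consecutive starting points.
Both results come from cancellation among sieve remainders whose moduli exceed
the length of the interval.
\end{abstract}

\section{Introduction}

Our first aim is to establish the following bound.

\begin{thm}\label{main}
For every $\eps>0$ there is an $N_0$ such that, whenever $N\ge N_0$ and
$M\ge0$,
\[
\pi(M+N)-\pi(M)\le\frac{2N}{\Log N+(1-\eps)(\Log\Log N)^2}.
\]
With the same $N_0$, for every $k\ge1$ and every $a$ prime to $k$,
\[
\pi(M+kN;k,a)-\pi(M;k,a)\le\frac{k}{\phi(k)}\,
\frac{2N}{\Log N+(1-\eps)(\Log\Log N)^2}.
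\]
\end{thm}

Bounds $2N/(\Log N+c)$ valid for every $M$ go back to van Lint \& Richert
\cite{vLR}. Montgomery \& Vaughan \cite{MV} reached $c=5/6$, Selberg
\cite[section~22]{Se} reached $c=2.81$, and Ramar\'e \& Schlage-Puchta
\cite{RS} reached $c=3.53$, the best value we know of in the literature.
Numerically explicit versions are given by Yamada \cite{Ya}. Constants below~$2$
are known when $M$ is restricted in terms of $N$; see Iwaniec \cite{Iw}.
Granville \cite{Gr1} showed that Siegel zeros would make the bounds of the
linear sieve sharp for intervals. Such zeros have recently been excluded
\cite{OA2} (see also \cite{Gr2}), and we use this fact once, in
Lemma~\ref{gall}.

One would most like to have $(2-\delta)N/\Log N$ for every $M$. We do not prove
this. We do prove that it can fail only on a very thin set.

\begin{thm}\label{thin}
For every $\eps>0$ there are $\delta>0$ and $N_0$ with the following property.
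If $N\ge N_0$, then any interval of length $\exp(N^{1/5})$ contains at most
$\exp(N^\eps)$ integers $M\ge0$ for which
\[
\pi(M+N)-\pi(M)>(2-\delta)\frac{N}{\Log N}.
\]
\end{thm}

For instance, take $N=(\Log X)^A$ with $A\ge5$. For a suitable
$\delta=\delta(A,\eps)>0$ and large $X$, there are at most $\exp((\Log X)^\eps)$
exceptions $M\le X$.

We sieve with the local models of \cite{RS}, but let their moduli go well past
$\sqrt N$. The remainders then involve $e(hM/n)$ for $n>N$, and nothing is known
about $M$. We factor $n=mpd$, where $m$ is large, $p$ is a prime and $d$ divides
a random integer $Q=N^{o(1)}$. Once $\lfloor M/m\rfloor$ is fixed modulo $Q$,
the sum over $d$ and $h$ is a function modulo $p$ of small quadratic mean. An
interpolation argument shows that these functions are also small at
$\lfloor M/m\rfloor$ for most $m$, unless $M$ is congruent to one fraction of
small height modulo nearly all large primes. In that case we beat the
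constant~$2$ directly.

The alternative between equidistribution and alignment with a fraction, reached
by interpolation, appears in the recent work \cite{OA1} on Jacobsthal's
function. It descends from the inverse sieve of Helfgott \& Venkatesh \cite{HV}
and Walsh \cite{Wa}. Our Lemma~\ref{interp} follows the pattern of list decoding,
as in \cite{GSS}, and fixing a class modulo $Q$ is in the spirit of Tao's entropy
decrement \cite{Ta}. Each prime factor $p'$ of $d$ raises the level of
distribution by a factor of about $\Log N/\Log p'$. Multiplying these factors
for a typical modulus gives the term $(\Log\Log N)^2$ with its coefficient~$1$,
and this is where our argument stops.

As for notation, $e(x)=\exp(2i\pi x)$, the letter $p$ always denotes a prime,
and $\omega(n)$ counts the prime factors of $n$. We fix $\eps\in(0,1/100)$, take
$N$ large in terms of $\eps$, and let $M$ be an integer. Implied constants may
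depend on $\eps$ but never on $M$. We set
\begin{gather*}
L=\Log N,\qquad \ell=\Log L,\qquad T=L^{1-\eps},\\
H=\exp((1-5\eps)\ell^2),\quad w_0=\exp(\ell^3),\quad w=\exp T,\quad
V=\exp(L^{1-\eps/2}).
\end{gather*}
Thus $L=H^{o(1)}$, $H=w_0^{o(1)}$, $w_0=w^{o(1)}$, $w^\ell=V^{o(1)}$ and
$V^\ell=N^{o(1)}$.

\section{Two quadratic inequalities}

Let $\cP$ be a finite set of primes, and let $F=(F_p)_{p\in\cP}$ be a family of
functions $F_p:\ZZ/p\ZZ\to\mathbb{C}$. We want to compare $\sum_p|F_p(b)|$, for
certain integers $b$, with the norm defined by
\[
\|F\|^2=\sum_{p\in\cP}\ \sum_{z\bmod p}|F_p(z)|^2 .
\]
When the integers $b$ are not too far apart, the pair counting behind
Gallagher's larger sieve \cite{Ga2} is enough.

\begin{lem}\label{pairs}
If $2\notin\cP$ and $\cC$ is a set of integers of diameter at most $X$, where
$X\ge1$, then
\[
\sum_{b\in\cC}\sum_{p\in\cP}|F_p(b)|\le
\|F\|\Bigl(\sqrt{|\cC|\,|\cP|}+|\cC|\sqrt{\Log X}\Bigr).
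\]
\end{lem}

\begin{dem}
By Cauchy's inequality, the square of the left-hand side is at most $\|F\|^2$
times the number of triples $(b,b',p)$ with $p\mid b-b'$. This number is at most
$|\cC||\cP|+|\cC|^2\Log X$.
\end{dem}

This will serve for Theorem~\ref{thin}. For Theorem~\ref{main} we have to deal
with the quotients $b_m$ defined by
\[
M=mb_m+\rho_m,\qquad 0\le\rho_m<m,\qquad 1\le m\le N .
\]
They may be arbitrarily far apart, but the points $(m,\rho_m)$ all lie in
$[0,N]^2$.

\begin{lem}\label{interp}
Let $\Omega_p\subset\ZZ/p\ZZ$ be given for $p\in\cP$, and set
$K=\sum_p|\Omega_p|\Log p$. There is a non-zero $f\in\ZZ[x,y]$ of degree at most
$\sqrt K$ such that every $m\le N$ with $f(m,\rho_m)\ne0$ satisfies
\[
\sum_{p:\ b_m\in\Omega_p}\Log p\le 2L\sqrt K .
\]
\end{lem}

\begin{dem}
Put $\Delta=\lfloor\sqrt K\rfloor$. The number of polynomials of degree at most
$\Delta$ with integer coefficients in $[0,\exp(2\sqrt K)]$ exceeds
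\[
\exp\bigl(\sqrt K(\Delta+1)(\Delta+2)\bigr)\ge\exp((\Delta+1)K).
\]
To each of them we attach the reductions modulo $p$ of $f(x,M-zx)$, for all
$p\in\cP$ and $z\in\Omega_p$. These data take at most $\exp((\Delta+1)K)$
values, so two of our polynomials have the same data. Let $f$ be their
difference. If $b_m\equiv z\pmod p$ with $z\in\Omega_p$, then
$\rho_m\equiv M-zm\pmod p$, and hence $p\mid f(m,\rho_m)$. We conclude by
noting that
\[
|f(m,\rho_m)|\le(\Delta+1)^2\exp(2\sqrt K)N^\Delta\le\exp(2L\sqrt K).
\]
\end{dem}

\begin{lem}\label{soft}
For any family $F=(F_p)_{p\le w}$ there is a non-zero $f\in\ZZ[x,y]$ of degree
at most $w^2$ such that $\sum_p|F_p(b_m)|\le L^3\|F\|$ for every $m\le N$ with
$f(m,\rho_m)\ne0$.
\end{lem}

\begin{dem}
For each $j\ge0$ with $2^j\le w$, apply Lemma~\ref{interp} to the sets
\[
\Omega_p=\{z:\ 2^{-j-1}\|F\|<|F_p(z)|\le2^{-j}\|F\|\},
\]
for which $K\le4^{j+1}T$. Let $f$ be the product of the polynomials so obtained.
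Its degree is at most $4w\sqrt T\le w^2$. When $f(m,\rho_m)\neq0$, each of the
$O(L)$ values of $j$ contributes $O(L^{3/2}\|F\|)$ to our sum. The remaining
terms are each at most $\|F\|/w$.
\end{dem}

The curve $f=0$ can contain many of our points only if it has linear
components. We single out the lines that matter, independently of $F$.

\begin{defi}
A line is \emph{rich} if it contains at least $N/V$ of the points $(m,\rho_m)$.
We let $\Xi$ be the set of ordinates at which rich lines meet the axis $x=0$,
written as reduced fractions $u/v$ with $v\ge1$. A positive integer is
\emph{aligned} if, for some $u/v\in\Xi$, all its prime factors larger than $V^3$
divide $vM-u$.
\end{defi}

Note that a multiple of a non-aligned integer is not aligned.

\begin{lem}\label{lines}
We have $|\Xi|\le2V$, and every $u/v\in\Xi$ satisfies $v\le2V$ and $|u|\le4VN$.
If $(m,\rho_m)$ lies on a rich line, then $m$ is aligned.
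\end{lem}

\begin{dem}
Two lines share at most one point, so $k=\lfloor2V\rfloor+1$ rich lines would
cover at least $kN/V-k^2>N$ points. Hence $|\Xi|\le2V$.

A rich line is not vertical, so it has an equation $v_0y=u_0+jx$ in integers,
with $v_0\ge1$ and $(v_0,j)=1$. Its consecutive integer points differ by the
vector with coordinates $v_0$ and $j$. Therefore $v_0,|j|\le2V$, and
$|u_0|\le4VN$. If $(m,\rho_m)$ lies on the line, then $m$ divides
$v_0(M-\rho_m)+jm=v_0M-u_0$. Reducing $u_0/v_0$ removes no prime larger than
$2V$.
\end{dem}

We arrive at the inequality we shall use.

\begin{thm}\label{quad}
For any family $F=(F_p)_{p\le w}$, all but $O(w^2N/V)$ of the non-aligned
integers $m\le N$ satisfy
\[
\sum_{p\le w}|F_p(b_m)|\le L^3\|F\| .
\]
\end{thm}

\begin{dem}
Factor the polynomial of Lemma~\ref{soft} over $\mathbb{Q}$. By
Lemma~\ref{lines}, each linear factor vanishes at fewer than $N/V$ points
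$(m,\rho_m)$ with $m$ not aligned. By the uniform Bombieri-Pila bound
\cite[Theorem~3]{CCDN}, an irreducible factor of degree $d\ge2$ has
$O(d^3N^{1/d}(L+d))$ integer zeros in $[0,N]^2$, with an absolute implied
constant. These factors together account for at most $N^{1/2+o(1)}$ points.
\end{dem}

\section{Multiples of a large modulus in an interval}

Fix a non-negative Schwartz function $\psi$ of integral $1$ whose Fourier
transform is supported in $[-1,1]$. We set
\[
W(x)=\Bigl(1+\frac1L\Bigr)\frac{L^2}{N}\int_{-N/L}^{N+N/L}
\psi\Bigl(\frac{L^2(x-y)}{N}\Bigr)dy
\]
and $\widehat W(\theta)=\int W(x)e(\theta x)\,dx$. Then $W\ge0$ everywhere,
$W\ge1$ on $[0,N]$, and $\widehat W(\theta)=0$ for $|\theta|\ge L^2/N$.
Furthermore,
\begin{equation}\label{W}
\widehat W(0)=N(1+O(1/L)),\qquad \widehat W\ll N,\qquad \widehat W'\ll N^2 .
\end{equation}
The Poisson summation formula gives
\begin{equation}\label{poisson}
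r(d):=\sum_{n:\ d\mid M+n}W(n)-\frac{\widehat W(0)}{d}
=\frac1d\sum_{h\ne0}\widehat W\Bigl(\frac hd\Bigr)e\Bigl(\frac{hM}{d}\Bigr).
\end{equation}
In particular $r(d)=0$ for $d\le N/L^2$.

To go up to $NH$, we define a multiplicative function $t\ge1$ on the squarefree
integers having no prime factor above $w$ by
\[
t(p)=1\quad(p\le w_0),\qquad t(p)=T/\Log p\quad(w_0<p\le w).
\]
Let $\cS$ be the set of such integers $s$ with $s\le w^{2\ell}$ and
$t(s)\ge\exp((1-4\eps)\ell^2)$.

\begin{thm}\label{level}
Let $D\le N$. Let $\alpha$ be supported on the $s\in\cS$ with $s\le NH/D$, and
assume that $|\alpha(s)|\le3^{\omega(s)}$. Then
\[
\sum_{\substack{D/4<m\le D\\ m\ \mathrm{not\ aligned}}}
\Bigl|\sum_s\alpha(s)r(ms)\Bigr|\ll N\exp(-\eps\ell^2/3).
\]
\end{thm}

\begin{dem}
We may assume that $D\ge N/w^{3\ell}$, as otherwise every $r(ms)$ vanishes. Only
the frequencies $0<|h|\le H_1=HL^2$ occur in \eqref{poisson}. Write $s=pd$,
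where $p$ is the largest prime factor of $s$. Then
\begin{equation}\label{range}
w_0<p\le w,\qquad d\le w^{2\ell},\qquad t(d)\ge t_0:=H\exp(\eps\ell^2)/L .
\end{equation}
The variables $h,p,d$ are restricted in this way throughout the proof.

We first remove the smooth dependence on $m$. Cut $(D/4,D]$ into at most $w_0$
intervals of length at most $D/w_0$, and let $m^*$ be the right endpoint of the
one containing $m$. By \eqref{W} and the support of $\widehat W$, replacing $m$
by $m^*$ changes $\widehat W(h/(ms))$ by $O(NL^2/w_0)$. Also
$e(hM/(ms))=e(hb_m/s)+O(H_1/w_0)$. Since $\sum_s3^{\omega(s)}/s\ll L^3$, we get
\begin{equation}\label{frozen}
\frac mN\sum_s\alpha(s)r(ms)=\sum_{p,d,h}\frac{\beta(p,d,h)}{pd}\,
e\Bigl(\frac{hb_m}{pd}\Bigr)+O\Bigl(\frac{L^3H_1^2}{w_0}\Bigr).
\end{equation}
Here $\beta(p,d,h)\ll3^{\omega(d)}$ depends on $m$ only through $m^*$, and
vanishes when $p\mid d$. The error term is admissible.

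Let $Q$ be a random squarefree integer, in which each prime $p'\le w$ is
included independently with probability $t(p')/p'$. Then $d\mid Q$ with
probability $t(d)/d$. Define
\[
F_p(z)=\frac1p\sum_{d\mid Q}\sum_h\frac{\beta(p,d,h)}{t(d)}\,
e\Bigl(\frac{hb_m\overline p}{d}\Bigr)e\Bigl(\frac{hz\overline d}{p}\Bigr),
\]
where a bar denotes the inverse modulo the denominator. By the Chinese remainder
theorem, the sum on the right of \eqref{frozen} equals $\EE\sum_pF_p(b_m)$. The
family $F$ depends on $m$ only through $m^*$ and $b_m\bmod Q$. For a given $Q$,
therefore, at most $w_0Q$ different families occur.

All these families satisfy $\|F\|^2\ll U$ (by Parseval's identity) and
$\sum_p\max_z|F_p(z)|\ll U_1$, where
\[
U=\sum_{d,d'\mid Q}\frac{3^{\omega(d)+\omega(d')}}{t(d)t(d')}
\sum_{h,h'}\ \sum_{p\mid hd'-h'd}\frac1p,\qquad
U_1=H_1L\sum_{d\mid Q}\frac{3^{\omega(d)}}{t(d)} .
\]
To average these two quantities we use
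\[
\frac{\mathbb{P}([d,d']\mid Q)}{t(d)t(d')}=\frac1{[d,d']\,t((d,d'))},\qquad
\sum_{d,d'}\frac{3^{\omega(d)+\omega(d')}}{[d,d']}
\le\prod_{p'\le w}\Bigl(1+\frac{15}{p'}\Bigr)\ll L^{15}.
\]
This gives $\EE\,U_1^2\ll H_1^2L^{17}$ at once. As for $U$, fix $d$ and $d'$.
At most $2H_1$ pairs $(h,h')$ satisfy $hd'=h'd$. If there is such a pair, then
$d$ and $d'$ have the same prime factors above $w_0$, because $H_1<w_0$; so
$t((d,d'))=t(d)\ge t_0$. For every other pair, the sum over $p$ is at most
$L/w_0$. Hence
\[
\EE\,U\ll L^{16}\bigl(H_1/t_0+H_1^2/w_0\bigr)\ll L^{19}\exp(-\eps\ell^2).
\]

Let $\vartheta D$ be the number of non-aligned $m\in(D/4,D]$ for which
$\sum_p|F_p(b_m)|>L^3\|F\|$. We always have $\vartheta\le1$. When
$Q\le\sqrt V$, we apply Theorem~\ref{quad} to each family and obtain
\[
\vartheta\ll\frac{w_0\sqrt V\,w^2N}{VD}\le V^{-1/3}.
\]
Since $t(p')\Log p'\le T$ for all $p'\le w$, we also have
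\[
\EE\,Q^{1/T}=\prod_{p'\le w}\Bigl(1+\frac{t(p')}{p'}\bigl(p'^{1/T}-1\bigr)\Bigr)
\le\prod_{p'\le w}\Bigl(1+\frac2{p'}\Bigr)\ll L^2 .
\]
So $Q>\sqrt V$ has probability $O(L^2\exp(-L^{\eps/2}/2))$, and consequently
$\EE\,\vartheta^2\ll\exp(-L^{\eps/2}/3)$. Cauchy's inequality now yields
\[
\EE\sum_m\sum_p|F_p(b_m)|\ll
DL^3\sqrt{\EE\,U}+D\sqrt{\EE\,\vartheta^2\;\EE\,U_1^2}
\ll D\exp(-\eps\ell^2/3).
\]
Together with \eqref{frozen}, this proves the theorem.
\end{dem}

\section{Local models beyond the square root}

\subsection{Choice of the moduli}\label{choice}

Let $\mathcal{A}$ be the set of $n\in[1,N]$ such that $M+n$ has no prime factor
up to $N^{2/3}$, and let $Z=Z(M)$ be its cardinality. For squarefree $q$, the
local model of \cite{RS} is the normalized Ramanujan sum
\[
\varphi_q^*(n)=\frac{\mu(q)c_q(n)}{\phi(q)}
=\frac1{\phi(q)}\sum_{d\mid(q,n)}\mu(d)d .
\]
Given a set $\cQ$ of squarefree integers up to $N^{2/3}$, we put
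\[
G=\sum_{q\in\cQ}\frac1{\phi(q)},\qquad
\Psi(n)=\sum_{q\in\cQ}\varphi_q^*(M+n)=\sum_{d\mid M+n}\lambda_d,
\]
where $\lambda_d=\mu(d)d\sum_{q\in\cQ,\,d\mid q}1/\phi(q)\ll L$. We have
$\Psi=G$ on $\mathcal{A}$. By orthogonality of the Ramanujan sums, the mean
value $\sum\lambda_d\lambda_{d'}/[d,d']$ of $\Psi^2$ is $G$. Therefore
\begin{equation}\label{basic}
ZG^2+\sum_{\substack{1\le n\le N\\ n\notin\mathcal{A}}}\Psi(n)^2
\le\sum_nW(n)\Psi(n)^2=\widehat W(0)G+\fR,
\end{equation}
with
\begin{equation}\label{R}
\fR=\sum_{q,q'\in\cQ}\frac1{\phi(q)\phi(q')}
\sum_{d\mid q,\ d'\mid q'}\mu(d)\mu(d')dd'\,r([d,d']).
\end{equation}
In particular,
\begin{equation}\label{concl}
Z\le\frac{N}{G-O(1)}\qquad\text{if $G\asymp L$ and $\fR\ll N$.}
\end{equation}

We now describe our main choice of $\cQ$. Write a squarefree $q$ as $ms$, where
$s$ collects the prime factors up to $w$. We call $q$ \emph{good} when both of
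the following lines hold:
\begin{gather}
s\le w^\ell,\qquad t(s)\ge\exp\bigl((\tfrac12-2\eps)\ell^2\bigr),\label{goods}\\
\omega(m)\le\ell,\qquad m\text{ is not aligned}.\label{goodm}
\end{gather}
Let $m^+$ be the least power of $2$ that is at least $m$. Set $R=\sqrt{NH}$ and
$R_0=N/(L^2R)$. We take for $\cQ_1$ the set of all squarefree $q\le R_0$,
together with all good $q$ such that $m^+s\le R$.

\subsection{Study of the remainder}

\begin{lem}\label{rem}
When $\cQ=\cQ_1$, we have $\fR\ll N$.
\end{lem}

\begin{dem}
A term of \eqref{R} vanishes unless $[d,d']>N/L^2$. So the moduli up to $R_0$
contribute nothing, and we may let $q=ms$ and $q'=m's'$ run over all good
integers with $m^+s\le R$ and $m'^+s'\le R$.

In a non-zero term, the integer $qq'/[d,d']$ is less than $HL^2<w_0$. Hence $q$
and $q'$ share no prime above $w_0$, and each such prime of $q$ (respectively
$q'$) divides $d$ (respectively $d'$). Thus $(m,m')=1$, $d=mj$ and $d'=m'j'$,
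where $j\mid s$, $j'\mid s'$ and $t([j,j'])=t(s)t(s')$. In particular
$[j,j']\in\cS$.

Fix $m^+=D_1$ and $m'^+=D_2$, which can be done in $O(L^2)$ ways. The
corresponding part of $\fR$ is
\[
\sum_{(m,m')=1}\frac{\mu(mm')mm'}{\phi(mm')}\sum_{n\in\cS}\alpha(n)r(mm'n),
\qquad\alpha(n)=\sum_{[j,j']=n}\nu_1(j)\nu_2(j').
\]
Here $\nu_i(j)=\mu(j)j\sum_s1/\phi(s)$, the sum being over the $s\le R/D_i$ that
satisfy \eqref{goods} and are multiples of $j$. We have
$|\nu_i(j)|\le\prod_{p\le w}(1-1/p)^{-1}\le L$, so that
$|\alpha(n)|\le L^23^{\omega(n)}$. Moreover $\alpha$ is supported on $n\le NH/D$,
where $D=D_1D_2$. The members of $\cS$ exceed $H$, so we may assume that
$D\le N$.

The product $mm'$ lies in $(D/4,D]$ and is not aligned. By \eqref{goodm}, each
of its values arises at most $4^\ell\le L^2$ times, and $mm'/\phi(mm')\ll1$.
Theorem~\ref{level} thus gives $\fR\ll L^6N\exp(-\eps\ell^2/3)\ll N$.
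\end{dem}

\section{Some arithmetical lemmas}

For $\xi=u/v\in\Xi$, we measure how far $M$ is from behaving like $\xi$ by
\[
\cE(\xi)=\{p:\ V^3<p\le\sqrt N,\ p\nmid vM-u\},\qquad
\sigma(\xi)=\sum_{p\in\cE(\xi)}\frac1p .
\]

\begin{lem}\label{mainterm}
There is a $C=C(\eps)$ such that, if $\sigma(\xi)>C$ for every $\xi\in\Xi$, then
the choice $\cQ=\cQ_1$ gives $2G\ge L+(1-6\eps)\ell^2$.
\end{lem}

\begin{dem}
Let $R_0\le x\le2R$. We count the squarefree $q\le x$ that are not good, by
means of the Tur\'an-Kubilius inequality
\begin{equation}\label{TK}
\sum_{q\le x}\Bigl|\sum_{p\mid q}f(p)-\sum_{p\le x}\frac{f(p)}p\Bigr|^2
\ll x\sum_{p\le x}\frac{|f(p)|^2}p .
\end{equation}
As $\sum_{q\le x}\Log s\ll xT$, the condition $s\le w^\ell$ fails $O(x/\ell)$
times. Mertens' theorem gives
\[
\sum_{p\le w}\frac{\Log t(p)}p=\tfrac12(\Log T-3\Log\ell)^2+O(\ell)
\ge(\tfrac12-\eps)\ell^2,\qquad
\sum_{p\le w}\frac{\Log^2t(p)}p\ll\ell^3,
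\]
and $\sum_{w<p\le x}1/p\le\eps\ell+O(1)$. By \eqref{TK}, the conditions on
$t(s)$ and $\omega(m)$ also fail $O(x/\ell)$ times.

It remains to count the aligned $q$. We call $\sum1/p$ the mass of a set of
primes. A prime that divides $vM-u$ and $v'M-u'$, for two distinct members of
$\Xi$, divides the non-zero integer $uv'-u'v$. By Lemma~\ref{lines}, such primes
above $V^3$ have total mass $O(L/V)$. Remove them from $(V^3,N^{1/3}]$. The
remaining primes have a mass $\Sigma$ that tends to infinity with $N$. We
partition them into cells: one for each $u/v\in\Xi$, made of the primes dividing
$vM-u$, and a singleton for each other prime.

If some cell has mass at least $\Sigma/3$, call it $\cP_1$. Otherwise let
$\cP_1$ be a union of cells with mass between $\Sigma/3$ and $2\Sigma/3$. Let
$\cP_2$ be the union of the other cells. By our hypothesis, both sets have mass
at least $C-1$. An aligned integer has no prime factor in one of these two sets.
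So \eqref{TK} shows, for $C\ge2$, that there are $O(x/C)$ aligned integers up to
$x$, with an absolute implied constant.

Since $\sum_{q\le x}(q/\phi(q))^2\ll x$, Cauchy's inequality shows that the
squarefree $q\in(x/2,x]$ that are not good contribute $O(C^{-1/2})+o(1)$ to
$\sum1/\phi(q)$. The interval $(R_0,R]$ is covered by $O(\ell^2)$ such ranges,
and every good $q\le R/2$ belongs to $\cQ_1$. For $C$ large enough we thus get
\[
G\ge\sum_{q\le R/2}\frac{\mu^2(q)}{\phi(q)}-\frac{\eps\ell^2}4
\ge\Log\frac R2-\frac{\eps\ell^2}4 ,
\]
which is sufficient.
\end{dem}

When some $\sigma(\xi)$ is small, we shall need three results from the
literature.

\begin{lem}\label{gall}
There are absolute constants $a,b>0$ such that, when
$\exp(\sqrt{\Log x})\le Y\le x^b$ and $1/Y\le\theta\le1$,
\[
\sum_{f\le Y}\ \sideset{}{^*}\sum_{\chi\bmod f}
\Bigl|\sum_{x<p\le(1+\theta)x}\chi(p)\Log p-\mathbf{1}_{f=1}\,\theta x\Bigr|
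\ll\theta x\exp\Bigl(-a\frac{\Log x}{\Log Y}\Bigr),
\]
where the star restricts the sum to primitive characters.
\end{lem}

\begin{dem}
This is Gallagher's \cite[Theorem~7]{Ga1}, apart from one term
$O(\theta x^{\beta})$ coming from a possible exceptional zero $\beta$. By
\cite{OA2} (see also \cite{Gr2}), every real zero of a real primitive
$L$-function of conductor $f\ge3$ satisfies $1-\beta\gg1/\Log f$. That term is
therefore absorbed on decreasing $a$.
\end{dem}

\begin{lem}[Erd\H os \& Ruzsa \cite{ER}]\label{ER}
For every $C$ there is a $c_1>0$ such that, if $\cE$ is a set of primes with
$\sum_{p\in\cE}1/p\le C$ and $x\ge1$, then at least $c_1x$ positive integers up
to $x$ have no prime factor in $\cE$.
\end{lem}

\begin{lem}[Fundamental lemma, {\cite[chapter~6]{FI}}]\label{FL}
Let $P$ be a product of distinct primes up to $z$, and let $g$ be multiplicative
with $0\le g(p)\le\min(1/2,2/p)$ for $p\mid P$. Let $(a_n)$ be a finite
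non-negative sequence such that $\sum_{j\mid n}a_n=Xg(j)+E(j)$ for $j\mid P$.
Then, for $\tau\ge1$,
\[
\sum_{(n,P)=1}a_n=\bigl(1+O(\exp(-\tau))\bigr)X\prod_{p\mid P}(1-g(p))
+O\Bigl(\sum_{j\mid P,\ j\le z^\tau}|E(j)|\Bigr).
\]
\end{lem}

\section{When $M$ behaves like a fraction}

In this case we exploit the second term on the left of \eqref{basic}.

\begin{lem}\label{struct}
For every $C>0$ there is a $c>0$ with the following property. If $N$ is large
enough and $\sigma(\xi)\le C$ for some $\xi\in\Xi$, then $Z\le(2-c)N/L$.
\end{lem}

The proof occupies this section. Write $\xi=u/v$ and $\cE=\cE(\xi)$. Let
$\eta\in(0,1/10)$ be a constant to be chosen, and take for $\cQ$ all the
squarefree $q\le R_1=N^{1/2-\eta}$. Then $\fR=0$ and $G=(1/2-\eta)L+O(1)$.
Implied constants may now depend on $C$ and $\eta$. We shall repeatedly use the
identity
\begin{equation}\label{ident}
v(M+n)=(vM-u)+(vn+u).
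\end{equation}

\subsubsection*{A sequence outside $\mathcal{A}$}

By Lemma~\ref{lines}, we can choose a sign and an $x\in[vN/5,6VN]$ such that
$\pm(x,x+vN/5]\subset(u,u+vN]$. Put $\theta=vN/(15x)$, so that
$1/(90V)\le\theta\le1/3$, and put $\kappa=\exp(-C-2)/10$. We let $y$ run over
the $O(VL)$ numbers $N^\kappa(1+\theta)^i<N^{1/10}$ with $i\ge0$. Let $\cP_y$ be
the set of primes in $(y,(1+\theta)y]$ that do not belong to $\cE$. By Mertens'
theorem,
\begin{equation}\label{Py}
1\le\sum_y|\cP_y|/y\ll1 .
\end{equation}

Let $\cU$ be the set of primes $p\le V^3$ that do not divide $v(vM-u)$. We let
$s$ run over the squarefree products of primes of $\cU$ with $s\le V^\ell$, and
we require $s$ to be even if $2\in\cU$. For each pair $(s,y)$, set $y'=x/(sy)$
and consider the integers $n$ such that
\begin{equation}\label{seq}
vn+u=\pm sp_1p_2,\qquad p_1\in\cP_y,\qquad y'<p_2\le(1+\theta)y' .
\end{equation}
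We give them the weight $a(n)=\Log p_2\le L$. They lie in $[1,N]$. Since
$y'>N^{4/5}$, each of them determines $s$, $p_1$, $p_2$ and $y$. By
\eqref{ident}, $p_1$ divides $M+n$, so none of them belongs to $\mathcal{A}$.

\subsubsection*{Its distribution in progressions}

Let $d\le N^{1/2-\eta/2}$ be squarefree and prime to $s(vM-u)$. A pair
$(p_1,p_2)$ yields an integer $n$ with $d\mid M+n$ exactly when
$\pm sp_1p_2\equiv u-vM\pmod{vd}$. This places $p_1p_2$ in one reduced class
modulo $vd$. We write the total weight of these $n$ as
\[
X_{s,y}\,g(d)+E_{s,y}(d),\qquad X_{s,y}=\frac{|\cP_y|\theta y'}{\phi(v)},\qquad
g(d)=\frac{\phi(v)}{\phi(vd)},
\]
and we claim that
\begin{equation}\label{BV}
\sum_{s,y}\sum_d|E_{s,y}(d)|\ll N/L^2 .
\end{equation}

Put $S_1(\chi)=\sum_{p_1\in\cP_y}\chi(p_1)$ and
$S_2(\chi)=\sum_{p_2}\chi(p_2)\Log p_2$, subtracting $\theta y'$ from the latter
when $\chi$ is principal. Neither $p_1$ nor $p_2$ divides $vd$, so we may pass
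to primitive characters and get
\[
\sum_d|E_{s,y}(d)|\ll\sum_{f\le N^{1/2-\eta/3}}\frac{L^2}{\max(f,v)}
\ \sideset{}{^*}\sum_{\chi\bmod f}|S_1(\chi)S_2(\chi)| .
\]
We have $\theta y'=vN/(15sy)$. By Lemma~\ref{gall}, the conductors $f\le V^5$
contribute $O(L^{-4}N|\cP_y|/(sy))$, and the sum of this over $s$ and $y$ is
$O(N/L^3)$. By the large sieve for characters, a range $Y<f\le2Y$ with
$V^5\le Y\le N^{1/2-\eta/3}$ contributes
\[
\ll L^3\Bigl(\frac{yy'}{Y}+\frac{yy'}{\sqrt y}+Y\sqrt{yy'}\Bigr)
\ll\frac{L^3x}{sV^5},
\]
since $yy'=x/s=N^{1+o(1)}$. Summing over dyadic $Y$, over $s$ and over $y$ gives
$O(L^6N/V^3)$. This proves \eqref{BV}.

\subsubsection*{Removing the small primes}

Let $\cB$ be the set of $n$ of the form \eqref{seq} for which $M+n$ has no prime
factor up to $V^3$. By \eqref{ident}, a prime $p\le V^3$ dividing $s(vM-u)$
never divides $M+n$. For the other primes, $g(p)=1/p$ if $p\mid v$, and
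$g(p)=1/(p-1)$ otherwise. Our parity condition on $s$ ensures that
$g(p)\le1/2$. The sifting density is
\[
\Pi_s=\frac{\phi(v)}v\prod_{p\in\cU,\ p\nmid s}\frac{p-2}{p-1}.
\]

Let $\cD$ be the set of squarefree $d\le R_1$ composed of primes of $\cE$. We
have $\sum_{d\in\cD}1/d\le\exp C$, and $g(d)=(1+o(1))/d$ uniformly on $\cD$. For
$d\in\cD$, let $B_{s,y}(d)$ be the weight of the $n\in\cB$ that come from
$(s,y)$ and satisfy $d\mid M+n$. Lemma~\ref{FL}, with $z=V^3$ and
$z^\tau=N^{\eta/2}$, gives
\begin{equation}\label{B}
B_{s,y}(d)=(1+o(1))\frac{X_{s,y}\Pi_s}{d}+E'_{s,y}(d),
\end{equation}
where $\sum_{s,y,d}|E'_{s,y}(d)|\ll N/L^2$ by \eqref{BV}.

Without the restriction $s\le V^\ell$, we would have
\[
\frac v{\phi(v)}\sum_s\frac{\Pi_s}s
=\prod_{p\in\cU}\Bigl(1-\frac1{p(p-1)}\Bigr)>0.37 .
\]
In this complete sum, the multiples of $p$ carry a proportion at most $2/p$ of
the total. The mean of $\Log s$ is thus $O(\Log V)$, and the restriction removes
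only a proportion $O(1/\ell)$. On using \eqref{Py}, and \eqref{B} with $d=1$, we
obtain
\begin{equation}\label{X}
X:=\sum_{s,y}X_{s,y}\Pi_s\ge\frac N{45},\qquad
\sum_{n\in\cB}a(n)=(1+o(1))X .
\end{equation}

\subsubsection*{The size of $\Psi$ on $\cB$}

When $d\le N$ is squarefree and has no prime factor up to $V^3$, we have
\[
\lambda_d=\frac{\mu(d)d}{\phi(d)}\sum_{\substack{q\le R_1/d\\ (q,d)=1}}
\frac{\mu^2(q)}{\phi(q)}=\mu(d)\sum_{i\le R_1/d}\frac1i+O(1).
\]
Let $n\in\cB$. By \eqref{ident}, the primes up to $R_1$ that divide $M+n$ are
$p_1$ and some primes of $\cE$. Hence
\[
\Psi(n)=\sum_{\substack{d\in\cD\\ d\mid M+n}}(\lambda_d+\lambda_{dp_1})
=\sum_{\substack{d\in\cD\\ d\mid M+n}}
\Bigl(\mu(d)\sum_{\substack{R_1/y<j\le R_1\\ d\mid j}}\frac dj+O(1)\Bigr).
\]
Each term is $O(L)$. We sum with the weights $a(n)$, insert \eqref{B}, and carry
out the sum over $d\mid j$. This leads to
\[
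\sum_{n\in\cB}a(n)\Psi(n)=\sum_{s,y}X_{s,y}\Pi_s
\sum_{\substack{R_1/y<j\le R_1\\ p\mid j\,\Rightarrow\,p\notin\cE}}\frac1j
+o(XL).
\]
By Lemma~\ref{ER} and partial summation, the inner sum is at least
$c_1\kappa L-1$. Cauchy's inequality, \eqref{X} and the bound $a(n)\le L$ then
give
\[
\sum_{n\in\cB}\Psi(n)^2\ge c_2NL,\qquad c_2=c_1^2\kappa^2/50 .
\]
We infer from \eqref{basic} that
\[
Z\le\Bigl(\frac2{1-2\eta}-4c_2+o(1)\Bigr)\frac NL .
\]
As $c_2$ does not depend on $\eta$, Lemma~\ref{struct} follows on taking $\eta$
small enough.

\section{Using the sieve inequality}

\subsection{Every starting point}

Take $C$ from Lemma~\ref{mainterm}. If $\sigma(\xi)>C$ for all $\xi\in\Xi$, we
apply \eqref{concl} with Lemmas~\ref{rem} and~\ref{mainterm}. Otherwise we apply
Lemma~\ref{struct}. In either case,
\begin{equation}\label{Zbound}
Z(M)\le\frac{2N}{L+(1-7\eps)\ell^2},
\end{equation}
and this holds for every integer $M$.

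Consider now an interval of length $kN$. Its members congruent to $a$ modulo $k$
are among the numbers $a'+kn$ with $1\le n\le N+1$, for some integer $a'$. Let
$\mathcal{N}$ be the set of $n\in[1,N]$ for which $a'+kn$ is a prime larger than
$N^{2/3}$. We choose an integer $M'$ through its residues modulo the primes
$p\le N^{2/3}$. When $p\nmid k$ we impose $kM'\equiv a'\pmod p$. When $p\mid k$
we take the residue uniformly and independently at random. Each
$n\in\mathcal{N}$ is then counted by $Z(M')$ with probability at least
$\phi(k)/k$, so that
\[
|\mathcal{N}|\le\frac k{\phi(k)}\max_{M'}Z(M').
\]
We have left out at most $N^{2/3}+1$ primes, which are absorbed on replacing
$7\eps$ by $8\eps$ in \eqref{Zbound}. Since $\eps$ is arbitrary,
Theorem~\ref{main} is proved.

\subsection{Lowering the constant 2}

For Theorem~\ref{thin}, the starting points themselves play the part of the
quotients $b_m$. Let $Q$ be the product of the primes up to $N^{\eps/2}$. We take
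for $\cQ$ the squarefree $q\le\sqrt N/L$, together with the numbers
\[
q=pd_0\in(\sqrt N/L,\,N^{0.501}],\qquad d_0\mid Q,\qquad
N^{0.23}<d_0\le N^{0.24}.
\]
Here $p>N^{1/4}$, and $\sum1/p\gg1$ for each $d_0$. We also have
$\sum1/d_0\gg L$. To see this, fix an integer $J>1/\eps$ and multiply $J$
distinct primes from $(N^{0.23/J},N^{0.235/J}]$ by a squarefree integer up to
$N^{0.005/J}$. Consequently $G\ge(1/2+c_3)L$ for some $c_3=c_3(\eps)>0$.

We have $\fR=\sum_{n>N/L^2}\gamma(n)r(n)$, where
$\gamma(n)=\sum_{[d,d']=n}\lambda_d\lambda_{d'}$ is at most $N^{o(1)}$ in
absolute value and does not depend on $M$. If $n>N/L^2$ and $\gamma(n)\ne0$,
then $n$ is squarefree and divides a product $qq'$ of members of $\cQ$ in which
$q=pd_0$ is of the second kind. Since $qq'/n\le N^{0.002}L^2$, we can write
$n=mpd$ with $d=(n,d_0)\ge N^{0.22}$. We fix one such factorization for each
$n$. By \eqref{poisson},
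\[
\fR=\sum_{m\le N}\frac Nm\sum_{0<|h|\le N^{0.003}}S_{m,h}(M),\qquad
S_{m,h}(M)=\sum_{p,d}\frac{\beta_{m,h}(p,d)}{pd}\,e\Bigl(\frac{hM}{mpd}\Bigr),
\]
with coefficients $|\beta_{m,h}(p,d)|\le N^{o(1)}$ that do not depend on $M$.

Fix $m$ and $h$. On a residue class of $M$ modulo $mQ$, we have
$S_{m,h}(M)=\sum_pF_p(M)$ for the single family
\[
F_p(z)=\frac1p\sum_d\frac{\beta_{m,h}(p,d)}d\,
e\Bigl(\frac{hM\overline p}{md}\Bigr)e\Bigl(\frac{hz\overline{md}}p\Bigr).
\]
As $|h|$ and $d$ are less than $p$, the frequencies $h\overline{md}$ are
distinct modulo $p$. Parseval's identity gives $\|F\|^2\le N^{-0.22+o(1)}$.

Now let $\cM$ be any set of more than $\exp(N^\eps)$ non-negative integers, of
diameter at most $\exp(N^{1/5})$. We apply Lemma~\ref{pairs} to each class of
$\cM$ modulo $mQ$, and sum over the classes by Cauchy's inequality. Since
$mQN\le|\cM|$, we get
\[
\sum_{M\in\cM}|S_{m,h}(M)|\le N^{-0.11+o(1)}
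\Bigl(\sqrt{mQN|\cM|}+N^{0.1}|\cM|\Bigr)\le N^{-0.01+o(1)}|\cM| .
\]
The average of $|\fR|$ over $\cM$ is thus at most $N^{0.993+o(1)}$. By
\eqref{concl}, at least one $M\in\cM$ satisfies
\[
\pi(M+N)-\pi(M)\le Z(M)+N^{2/3}\le(2-\delta)\frac NL ,
\]
where $\delta>0$ depends only on $c_3$. So $\cM$ cannot consist entirely of
exceptions, and Theorem~\ref{thin} is proved.

\end{document}
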